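\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amscd}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newcommand{\nc}{\newcommand}
\nc{\CC}{\mathbb{C}}\nc{\DD}{\mathbb{D}}\nc{\QQ}{\mathbb{Q}}\nc{\RR}{\mathbb{R}}
\nc{\ZZ}{\mathbb{Z}}\nc{\PP}{\mathbb{P}}\nc{\kk}{\Bbbk}
\nc{\cA}{\mathcal{A}}\nc{\cB}{\mathcal{B}}\nc{\cC}{\mathcal{C}}\nc{\cE}{\mathcal{E}}
\nc{\cF}{\mathcal{F}}\nc{\cG}{\mathcal{G}}\nc{\cI}{\mathcal{I}}\nc{\cJ}{\mathcal{J}}
\nc{\cK}{\mathcal{K}}\nc{\cL}{\mathcal{L}}\nc{\cM}{\mathcal{M}}\nc{\cN}{\mathcal{N}}
\nc{\cO}{\mathcal{O}}\nc{\cP}{\mathcal{P}}\nc{\cQ}{\mathcal{Q}}\nc{\cT}{\mathcal{T}}
\nc{\cZ}{\mathcal{Z}}
\nc{\rG}{\mathrm{G}}\nc{\rH}{\mathrm{H}}\nc{\rK}{\mathrm{K}}\nc{\KH}{\mathrm{KH}}
\nc{\bR}{\mathbf{R}}\nc{\bL}{\mathbf{L}}\nc{\bD}{\mathbf{D}}\nc{\Db}{\mathbf{D}^{\mathrm{b}}}
\nc{\sA}{\mathsf{A}}\nc{\sV}{\mathsf{V}}\nc{\sy}{\mathsf{y}}\nc{\se}{\mathsf{e}}
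\nc{\fm}{\mathfrak{m}}\nc{\fA}{\mathfrak{A}}\nc{\fJ}{\mathfrak{J}}
\nc{\tX}{{\tilde X}}\nc{\DB}{\underline{\Omega}^0}\nc{\Cech}{\check{\mathrm{C}}}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\End}{End}\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\Map}{Map}\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Ker}{Ker}\DeclareMathOperator{\Cone}{Cone}
\DeclareMathOperator{\Perf}{Perf}\DeclareMathOperator{\Kos}{Kos}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\title{Bondal--Orlov localization in algebraic K-theory}
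\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\pi\colon Y\to X$ be a proper morphism of quasi-projective schemes in characteristic zero with $\bR\pi_*\cO_Y=\cO_X$. We study the maps $\rK_n(\Db(Y)/\Ker\bR\pi_*)\to\rG_n(X)$, which the Bondal--Orlov localization conjecture predicts to be bijective for resolutions of rational singularities. Mauri and Shinder proved surjectivity for $n=0$ and $Y$ smooth. We prove, for arbitrary $Y$, bijectivity for $n=0$ and split surjectivity for every $n$. This is optimal: we construct a resolution of an isolated rational singularity for which injectivity fails for every $n\ge1$.
\end{abstract}

\maketitle

\section{Introduction}

Most of what is known about derived categories of coherent sheaves concerns smooth varieties, so it is natural to try to describe the derived category of a singular variety in terms of a resolution. For a proper morphism $\pi\colon Y\to X$ let us write
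\[
\cK_\pi:=\Ker\big(\bR\pi_*\colon\Db(Y)\to\Db(X)\big),\qquad \cQ_\pi:=\Db(Y)/\cK_\pi .
\]
The \emph{Bondal--Orlov localization conjecture} proposes such a description for rational singularities.

\begin{conjecture}[{\cite[Section 5]{BO02}, \cite[Conjecture 1.9]{Ef20}}]\label{conj:BO}
If $\pi\colon Y\to X$ is a resolution of a variety with rational singularities in characteristic zero, then $\bR\pi_*$ induces an equivalence $\cQ_\pi\to\Db(X)$.
\end{conjecture}

The conjecture was first established for fibers of dimension at most one \cite{BKS18}, for cones over projectively normal smooth Fano varieties \cite{Ef20} and for quotient singularities \cite{PS21}. Recently Shen and Sun \cite{SS26} proved it for fibers of dimension at most two, hence for threefolds, and Lank \cite{La26} proved it for singularities of klt type.

This paper is about what the conjecture predicts for the groups $\rG_n(X)=\rK_n(\Db(X))$. In each degree $n\ge0$ there are two statements:
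\begin{enumerate}
\item[(a$_n$)] the map $\bar\pi_*\colon\rK_n(\cQ_\pi)\to\rG_n(X)$ is surjective;
\item[(b$_n$)] the map $\bar\pi_*\colon\rK_n(\cQ_\pi)\to\rG_n(X)$ is injective.
\end{enumerate}
For arbitrary rational singularities, the closest earlier result is the theorem of Mauri and Shinder \cite[Theorem 1.2]{MS23}. It says that if $Y$ is smooth and $\bR\pi_*\cO_Y=\cO_X$, then the image of $\bR\pi_*$ generates $\Db(X)$ under shifts and cones. Thus (a$_0$) holds, as had been asked in \cite{PS21}.

We decide all the remaining statements. Our main result is that (b$_0$) and all (a$_n$) are true, with no assumption on the singularities of $X$ or $Y$.

\begin{theorem}\label{thm:main}
Let $\pi\colon Y\to X$ be a proper morphism of quasi-projective schemes over a field $\kk$ of characteristic zero such that $\bR\pi_*\cO_Y=\cO_X$.
\begin{enumerate}
\item[(i)] The map of spectra $\bar\pi_*\colon\rK(\cQ_\pi)\to\rG(X)$ has a section, and $\rK_0(\cQ_\pi)\to\rG_0(X)$ is an isomorphism.
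\item[(ii)] There is a complex
\begin{multline*}
\cdots\to\rK_n(\cK_\pi)\to\rG_n(Y)\xrightarrow{\pi_*}\rG_n(X)\to\rK_{n-1}(\cK_\pi)\to\cdots\\
\cdots\to\rK_0(\cK_\pi)\to\rG_0(Y)\xrightarrow{\pi_*}\rG_0(X)\to0
\end{multline*}
which is exact at every $\rG_n(Y)$ and every $\rG_n(X)$. Its homology at $\rK_{n-1}(\cK_\pi)$ is isomorphic to the kernel of $\rK_n(\cQ_\pi)\to\rG_n(X)$.
\end{enumerate}
\end{theorem}

In degree zero, \cite{MS23} provides generators for $\rG_0(X)$, and Theorem \ref{thm:main} provides the relations: they are the classes of complexes with zero direct image. In higher degrees one cannot replace $\rK_n(\cQ_\pi)$ by $\rG_n(Y)$ in (a$_n$), see Example \ref{ex:node}.

Our second result is that (b$_n$) is false for every $n\ge1$. So Theorem \ref{thm:main} cannot be improved in any degree, even for resolutions.

\begin{theorem}\label{thm:counter}
There is a complex affine variety $X$ with an isolated rational singularity and a resolution $\pi\colon\tX\to X$ such that, for every $n\ge1$, the kernel of $\rK_n(\cQ_\pi)_\QQ\to\rG_n(X)_\QQ$ contains a copy of the nonzero group $\rK_{n-1}(\CC)_\QQ$. In particular, the complex of Theorem \ref{thm:main}(ii) is not exact at any of the terms $\rK_n(\cK_\pi)$, $n\ge0$.
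\end{theorem}

Conjecture \ref{conj:BO} therefore fails for this resolution, in a way that K-theory detects. By \cite{La26} the singularity is not of klt type. Its dimension is very large, and we do not know the smallest dimension in which (b$_1$) fails. By \cite{SS26} it is at least four.

We now outline the proofs. When $X$ is smooth, $\bL\pi^*$ preserves bounded complexes and $\cQ_\pi\simeq\Db(X)$ for formal reasons. Gillet's descent theorem \cite{Gi84} expresses $\rG(X)$ through smooth schemes over $X$, so one would like to reduce to that case by base change. However, ordinary base change destroys the condition $\bR\pi_*\cO_Y=\cO_X$, and derived base change makes the structure sheaf unbounded. What survives is the analogous condition for Du Bois complexes (Proposition \ref{prop:acyclic}). It allows us to resolve $\pi$ by a semi-simplicial morphism whose terms are all Verdier localizations (Lemma \ref{lem:resolution}).

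For Theorem \ref{thm:counter} we start from a skew field containing elements $t$ and $y\neq0$ with $y=t^{-6}y^2t^6$. We build $\tX$ so that this relation solves a Maurer--Cartan equation on it (Lemma \ref{lem:MC}). The solution deforms the functor of global sections, and a version of Nakayama's lemma shows that the deformed functor still kills $\cK_\pi$ (Proposition \ref{prop:functor}). It then detects automorphisms in $\cQ_\pi$ which become the identity on $X$.

Finally, the generation statement of \cite{MS23} also extends to singular $Y$, with a bound on the number of cones that depends neither on the object nor on $\pi$.

\begin{corollary}\label{cor:cones}
In the setting of Theorem \ref{thm:main}, every object of $\Db(X)$ is isomorphic to one of the form
$\Cone\big(\bR\pi_*\cG_1\to\Cone(\bR\pi_*\cG_2\to\bR\pi_*\cG_3)\big)$ with $\cG_1,\cG_2,\cG_3\in\Db(Y)$.
\end{corollary}

\subsection*{Notation and conventions}
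Schemes are quasi-projective over a field $\kk$ of characteristic zero, and may be reducible or nonreduced. Triangulated categories carry their natural enhancements, $\rK$ is connective K-theory, and Verdier quotients are not idempotent completed. A thick subcategory $\cK\subset\cC$ then gives a cofiber sequence of spectra $\rK(\cK)\to\rK(\cC)\to\rK(\cC/\cK)$, see \cite[Section 3.2]{Sch11}. We use Quillen's localization and d\'evissage theorems \cite{Qu73} freely. The realization (homotopy colimit) of a semi-simplicial object is denoted by $|-|$.

\section{$\DB$-acyclic morphisms and the localization sequence}

Let $\DB_X\in\Db(X)$ be the zeroth Du Bois complex, that is, the derived direct image of the structure sheaf of a hyperresolution. We need the following standard properties \cite{DB81,GNPP88}.
\begin{enumerate}
\item[(D1)] The complex $\DB_X$ is functorial in $X$, depends only on $X_{\mathrm{red}}$, and is compatible with open restriction and field extension. The natural map $\cO_X\to\DB_X$ is an isomorphism if $X$ is smooth or a simple normal crossing (snc) divisor in a smooth variety.
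\item[(D2)] If $H$ is a general member of a base point free linear system, then $\DB_X\otimes^{\bL}\cO_H\simeq\DB_H$.
\item[(D3)] If $X$ is proper over $\CC$, then $\rH^i(X,\CC)\to\rH^i(X,\DB_X)$ is surjective, being the projection to $F^0/F^1$ for the Hodge filtration. The same holds for the cohomology of the total complex of a commutative square of proper schemes.
\end{enumerate}

\begin{definition}
A proper morphism $\pi\colon Y\to X$ is {\sf $\DB$-acyclic} if for every $X'\to X$ the base change $\pi'\colon Y'\to X'$ induces an isomorphism $\DB_{X'}\to\bR\pi'_*\DB_{Y'}$.
\end{definition}

These morphisms are stable under composition and base change, and include $X_{\mathrm{red}}\to X$.

\begin{proposition}\label{prop:acyclic}
A proper morphism $\pi\colon Y\to X$ with $\bR\pi_*\cO_Y=\cO_X$ is $\DB$-acyclic.
\end{proposition}

For base change to a point, the proof is the argument of Du Bois and Steenbrink used in \cite[Lemma 2.5]{MS23}. Burke \cite{Bu26} proves related statements for preimages of subvarieties, when $X$ and $Y$ have rational singularities, using Hodge modules. We pass from points to the general case by isolating a point of the bad locus, a method of Koll\'ar and Kov\'acs (see \cite{KK10}).

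\begin{lemma}\label{lem:fibers}
Let $g\colon Y\to X$ be a proper morphism over $\CC$ such that $\bR\Gamma(Y_x,\DB_{Y_x})=\CC$ for every closed point $x\in X$. Then $\DB_X\to\bR g_*\DB_Y$ is an isomorphism.
\end{lemma}

\begin{proof}
Let $\cC$ be the cone of this map. We use induction on $\dim X$. For a general hyperplane section $H\subset X$, property (D2) and the projection formula identify $\cC\otimes^\bL\cO_H$ with the corresponding cone for $g^{-1}(H)\to H$, which is zero. Hence $\cC$ has finite support.

Fix a closed point $x$. Extend $g$ to a morphism of projective schemes $\bar g\colon\bar Y\to\bar X$ with $\bar g^{-1}(X)=Y$. The square formed by $\bar g$ and $Y_x\to x$ gives two total complexes on $\bar X$,
\[
\cT_\CC=\big[\CC_{\bar X}\to\bR\bar g_*\CC_{\bar Y}\oplus\CC_x\to\bR\bar g_*\CC_{Y_x}\big],\qquad
\cT=\big[\DB_{\bar X}\to\bR\bar g_*\DB_{\bar Y}\oplus\DB_x\to\bR\bar g_*\DB_{Y_x}\big].
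\]
By hypothesis $\cT|_X\simeq\cC[-1]$. In the analytic topology we have a commutative diagram
\[
\begin{CD}
\rH^i(\bar X,\cT_\CC)@>>>\rH^i(\bar X,\cT)\\
@VVV @VVV\\
\mathcal H^i(\cT_\CC)_x@>>>\mathcal H^i(\cT)_x .
\end{CD}
\]
The top map is surjective by (D3). Since $\cT$ vanishes on a punctured neighbourhood of $x$, its stalk at $x$ splits off as a direct summand, so the right map is surjective too. The lower left group is zero by proper base change. Thus $\cC_x=0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:acyclic}]
Given $X'\to X$, all the data are defined over a finitely generated field, so by (D1) we may take $\kk=\CC$. Every closed fiber of $\pi'$ is a closed fiber $Y_x$ of $\pi$. The surjection of (D3) factors as
\[
\rH^i(Y_x,\CC)=(\mathrm R^i\pi_*\CC)_x\to(\mathrm R^i\pi_*\cO_Y^{\mathrm{an}})_x\to\rH^i(Y_x,\DB_{Y_x}).
\]
For $i>0$ the middle term vanishes by GAGA. For $i=0$ the target is $\CC$, because $Y_x$ is nonempty and connected. So Lemma \ref{lem:fibers} applies to $\pi'$.
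\end{proof}

An \emph{envelope} is a proper morphism which is surjective on points with values in every field. Let $U_\bullet\to U$ be an augmented semi-simplicial scheme. For a finite semi-simplicial set $S$, let $U^S$ be the $U$-scheme of maps $S\to U_\bullet$, so that $U^{\emptyset}=U$ and $U^{\Delta^n}=U_n$. We call $U_\bullet\to U$ a \emph{hyperenvelope} if all the maps $U_n\to U^{\partial\Delta^n}$, $n\ge0$, are envelopes.

The next lemma is Gillet's descent theorem \cite{Gi84}, see also \cite{GS96}. We include a proof because we need it without degeneracy maps.

\begin{lemma}\label{lem:descent}
If $U_\bullet\to U$ is a hyperenvelope, then $|\rG(U_\bullet)|\to\rG(U)$ is an equivalence.
\end{lemma}

\begin{proof}
Suppose first that $U_\bullet$ is the \v Cech nerve of an envelope. By d\'evissage we may assume $U$ reduced. The envelope then has a section over a dense open subset, and there the statement holds because the nerve is split. We conclude by localization and Noetherian induction.

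In general, consider the site of proper $U$-schemes whose coverings are the envelopes. Let $A$ be a spectrum with $\pi_iA=0$ for $i\gg0$. By the first case $V\mapsto\Map(\rG(V),A)$ is a sheaf of spaces. It is truncated because $\rG(V)$ is connective, so it sends $\infty$-connective maps to equivalences \cite[Lemma 6.5.2.9]{Lu09}. Now any map from a finite semi-simplicial set $S$ to $\Hom_U(V,U_\bullet)$ extends to the cone over $S$ after replacing $V$ by an envelope: one fills in the finitely many new simplices in turn. So the map from the colimit of the representable presheaves $U_\bullet$ to $U$ is $\infty$-connective after sheafification. We obtain $\Map(\rG(U),A)\simeq\Map(|\rG(U_\bullet)|,A)$ for all such $A$, which proves the lemma.
\end{proof}

\begin{lemma}\label{lem:resolution}
Let $\pi\colon Y\to X$ be $\DB$-acyclic. There are hyperenvelopes $X_\bullet\to X$ and $Y_\bullet\to Y$ and a morphism $\pi_\bullet\colon Y_\bullet\to X_\bullet$ over $\pi$ such that $\cQ_{\pi_n}\to\Db(X_n)$ is an equivalence for every $n\ge0$.
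\end{lemma}

\begin{proof}
Every scheme $U$ has a smooth envelope, by resolution of singularities and Noetherian induction. It also has an $\DB$-acyclic envelope $U'\to U$ with $U'$ an snc divisor, by the following construction from \cite{Sc07}. Embed $U$ as a nowhere dense closed subscheme of a smooth variety $V$, and choose a sequence of smooth blow-ups $V'\to V$ such that the reduced preimage $U'$ of $U$ is an snc divisor. The map $V'\to V$ is an envelope, and it is $\DB$-acyclic by Proposition \ref{prop:acyclic}. Both properties pass to $U'\to U$.

By induction on $n$, choose a smooth envelope $X_n\to X^{\partial\Delta^n}$, and then an $\DB$-acyclic envelope
\[
\rho_n\colon Y_n\to Y^{\partial\Delta^n}\times_{X^{\partial\Delta^n}}X_n
\]
with $Y_n$ an snc divisor. This defines the two hyperenvelopes and $\pi_\bullet$. If $S'$ is obtained from $S$ by attaching a $j$-simplex, then $Y^{S'}\to Y^S\times_{X^S}X^{S'}$ is a base change of $\rho_j$. Starting from $S=\emptyset$, we see that all the maps $Y^S\to X^S$ are $\DB$-acyclic. In particular $\pi_n$ is $\DB$-acyclic, and (D1) gives $\bR\pi_{n*}\cO_{Y_n}=\cO_{X_n}$.

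Since $X_n$ is smooth, $\bL\pi_n^*$ maps $\Db(X_n)$ to $\Db(Y_n)$. By the projection formula it is a fully faithful left adjoint of $\bR\pi_{n*}$, so $\bR\pi_{n*}$ is a Verdier localization.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Proposition \ref{prop:acyclic} we can choose $\pi_\bullet$ as in Lemma \ref{lem:resolution}. Pushforward along the face maps and the augmentation preserves the kernel categories, so we have a commutative diagram
\[
\begin{CD}
|\rG(Y_\bullet)|@>>>|\rK(\cQ_{\pi_\bullet})|@>{\sim}>>|\rG(X_\bullet)|\\
@V{\simeq}VV @VVV @VV{\simeq}V\\
\rG(Y)@>{q}>>\rK(\cQ_\pi)@>{\bar\pi_*}>>\rG(X).
\end{CD}
\]
The outer vertical maps are equivalences by Lemma \ref{lem:descent}. The middle one therefore gives a map $s\colon\rG(X)\to\rK(\cQ_\pi)$ with
\[
\bar\pi_*\circ s\simeq\mathrm{id},\qquad s\circ\pi_*\simeq q .
\]
Since $q$ is surjective on $\rK_0$, so is $s$. This proves (i).

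For (ii), consider the long exact sequence of $\rK(\cK_\pi)\to\rG(Y)\to\rK(\cQ_\pi)$. The image of $q$ lies in the subgroups $s(\rG_n(X))\subset\rK_n(\cQ_\pi)$. Replacing each $\rK_n(\cQ_\pi)$ by this subgroup gives a subcomplex, which is the complex in (ii). The quotient complex has zero differential, and its only terms are the groups $\rK_n(\cQ_\pi)/s(\rG_n(X))\simeq\Ker\bar\pi_*$. The description of the homology follows.
\end{proof}

The corollary follows from surjectivity on $\rG_0$ by a variant of Thomason's argument on dense subcategories \cite{Th97}.

\begin{proof}[Proof of Corollary \ref{cor:cones}]
Let $\cI$ be the essential image of $\bR\pi_*$. It is closed under sums and shifts. Every $F\in\Db(X)$ is a summand of an object of $\cI$, by Kawamata's truncation argument recalled in \cite{MS23}: for $m\gg0$ the first map of the triangle
\[
\bR\pi_*\tau_{<-m}\bL\pi^*F\to F\to\bR\pi_*\tau_{\ge-m}\bL\pi^*F
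\]
vanishes for degree reasons. So the quotient $\Pi$ of the monoid of isomorphism classes in $\Db(X)$ by the submonoid $\cI$ is a group.

Call $(A,B,C)$ a \emph{decomposition} of $F$ if there are triangles $A\to F'\to B$ and $F'\to F\to C$. We must find a decomposition of $F$ with entries in $\cI$. The classes of decompositions of $0$ form a submonoid $\Sigma\subset\Pi^3$. It contains the subgroups
\[
\{(a,a[1],0)\},\qquad\{(a,0,a[1])\},\qquad\{(0,a,a[1])\}\qquad(a\in\Pi).
\]
Modulo their sum, the three copies of $\Pi$ are identified and $a[1]=-a$. For a triangle $A\to B\to C$, the triple $(B,A[1],C[1])$ and its shift lie in $\Sigma$, and they give the classes $\pm([B]-[A]-[C])$. So $\Sigma$ contains a subgroup with quotient $\rG_0(X)/\pi_*\rG_0(Y)$. This is zero by Theorem \ref{thm:main}, hence $\Sigma=\Pi^3$.

Adding a suitable decomposition of $0$ to $(F,0,0)$, we get a decomposition of $F$ whose entries vanish in $\Pi$. Each entry then lies in $\cI$ after adding an object of $\cI$. This can be arranged by adding triples $(I,I[1],0)$ and $(0,I,I[1])$ with $I\in\cI$.
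\end{proof}

\section{Counterexamples in positive degrees}

From now on $\kk=\CC$. We first show that the boundary maps in Theorem \ref{thm:main}(ii) can be nonzero.

\begin{example}\label{ex:node}
Let $\tX$ be the total space of $\cO_{\PP^1}(-1)^{\oplus2}$, and let $\pi$ contract its zero section $C$ to an ordinary double point. The class of $\cO_C(-1)$ in $\rK_0(\cK_\pi)$ is nonzero, as one sees from the length at the generic point of $C$. It vanishes in $\rG_0(\tX)=\rK_0(\PP^1)$, because $[\cO_C]=(1-[\cO(1)])^2=0$. Conjecture \ref{conj:BO} holds here \cite[Theorem 2.14]{BKS18}, so $\rG_1(\tX)\to\rG_1(X)$ is not surjective.
\end{example}

The rest of the section proves Theorem \ref{thm:counter}. The numerical constants are chosen for convenience.

\subsection*{The coefficients}
Let $\Lambda$ be the $\CC$-algebra with basis $y^at^j$, where $a\in\RR_{\ge0}$ and $j\in\ZZ$, and with product
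\[
y^at^j\cdot y^bt^l=y^{a+2^{j/6}b}\,t^{j+l}.
\]
It satisfies the Baumslag--Solitar relation $y=t^{-6}y^2t^6$. The monomials with $a>0$ span a two-sided ideal $\fm$, and $\fm=\fm^2$. The idea of using an idempotent ideal which obeys Nakayama's lemma goes back to Keller's counterexample to the smashing conjecture \cite{Ke94}.

Let $L$ be the fraction field of the commutative domain spanned by the $y^a$. Conjugation by $t$ gives an automorphism $\sigma$ of $L$. Let $\DD\supset\Lambda$ be the skew field of fractions of the principal ideal domain $L[t;\sigma]$. Let $u$ be a central variable of cohomological degree $2$. We view $\Lambda[u^{\pm1}]$ and $\DD[u^{\pm1}]$ as dg algebras with zero differential.

\begin{lemma}\label{lem:nakayama}
Let $N$ be a right dg module obtained from $\Lambda[u^{\pm1}]$ by finitely many shifts and cones. If $N\otimes^\bL_\Lambda\Lambda/\fm=0$, then $N\otimes^\bL_\Lambda\DD=0$.
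\end{lemma}

\begin{proof}
We may take $N$ semi-free, with a finite basis in degrees $0$ and $1$. Then $N/N\fm$ is contractible. Lifting a contracting homotopy gives $h$ with $dh+hd=1+A$, where the matrix $A$ has entries in $\fm$. If $v$ is a nonzero row vector over $\Lambda$, then every exponent of $y$ in $vA$ exceeds the least exponent of $y$ in $v$. Hence $v(1+A)\ne0$. Clearing denominators on the left, we get the same for row vectors over $\DD$. So the null-homotopic endomorphism $1+A$ of $N\otimes_\Lambda\DD$ is invertible.
\end{proof}

\begin{lemma}\label{lem:symbol}
Let $c=1\pm t^{-24}y^2\in\DD^\times$. For $n\ge1$, multiplication by $[c]\in\rK_1(\DD)$ gives an injection $\rK_{n-1}(\CC)_\QQ\to\rK_n(\Perf\DD[u^{\pm1}])_\QQ$.
\end{lemma}

\begin{proof}
The $t$-adic valuation of $\DD$ has residue field $L$. The boundary map $\rK_n(\DD)\to\rK_{n-1}(L)$ is $\rK_*(\CC)$-linear, so it sends $[c]\cdot a$ to $\pm24a$. The map $\rK_*(\CC)\to\rK_*(L)$ is injective, since $L$ is a filtered union of algebras with a $\CC$-point.

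It remains to see that $\rK_n(\DD)\to\rK_n(\Perf\DD[u^{\pm1}])$ is injective. As $\rK(\DD)=\KH(\DD)$, it suffices to check this for homotopy K-theory. The dg algebra $\DD[u^{\pm1}]$ is Morita equivalent to the dg orbit category of $\Perf\DD$ by the shift $[2]$. Hence \cite[Theorem 1.5]{Ta15} gives a cofiber sequence
\[
\KH(\DD)\xrightarrow{[2]-\mathrm{id}}\KH(\DD)\to\KH(\DD[u^{\pm1}]),
\]
and its first map is zero.
\end{proof}

\subsection*{A quadratic relation on a cone}
Put
\[
R=\CC[z_1,\dots,z_{13}]/(f_1,\dots,f_6),\qquad f_\alpha=z_\alpha^2+\sum_{i>6}c_{\alpha i}z_i^2,
\]
with general coefficients $c_{\alpha i}$. Then $C=\Proj R$ is a smooth Fano complete intersection, and $\bR\Gamma(C,\cO(j))=R_j$ for $j\ge0$. Let $T$ be the total space of $\cO_C(-1)$, with zero section $C$. It has dimension $7$ and is projective over $\Spec R$. We have $\bR\Gamma(T,\cO_T)=R$ and $\bR\Gamma(T,\cO_{jC})=R/R_{\ge j}$.

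We use a Clifford module attached to these quadrics, in the manner of \cite{BEH87}. Let $U=\bigwedge^\bullet\CC^{13}$, with generators in degree $-1$. Let $\varepsilon_i,\iota_i\in\End U$ be the exterior multiplications and contractions, and let $\varpi$ be the projector onto $\bigwedge^0$. The graded algebra
\[
\sA=\End(U)\otimes\Mat_3(\Lambda)[u^{\pm1}]\qquad\text{acts on the left on}\qquad\sV=U\otimes\Lambda^3[u^{\pm1}].
\]
Let $\sA_+\subset\sA$ be the ideal of elements with coefficients in $\fm$. Writing $\se_{ij}$ for the matrix units, define commuting elements of degree $2$ by
\[
\lambda_i=t^{-1}u\,\se_{ii},\quad\lambda_{3+i}=tu\,\se_{ii}\quad(i=1,2,3),\qquad\lambda_i=\sum_{\alpha=1}^6c_{\alpha i}\lambda_\alpha\quad(i>6).
\]
The elements $\gamma_i=\iota_i+\lambda_i\varepsilon_i$ have degree $1$, anticommute pairwise, and satisfy $\gamma_i^2=\lambda_i$. Hence $\gamma=\sum z_i\gamma_i\in R\otimes\sA$ satisfies $\gamma^2=\sum f_\alpha\lambda_\alpha=0$.

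Let $\partial_i=[\gamma_i,-]$ be the graded commutator, so that $\partial_i^2=[\lambda_i,-]$. For the six pairs $i\ne j$ in $\{1,2,3\}$ put
\[
\sy_{ij}=\varpi\,y\,u^{-12}\se_{ij}\in\sA_+^{-24}.
\]
Then, whenever $\{i,j,k\}=\{1,2,3\}$,
\begin{equation}\label{eq:relation}
\big[\partial_i^{12}\sy_{ij},\,\partial_{3+k}^{12}\sy_{jk}\big]=\big[\varpi\,t^{-6}y\,u^{-6}\se_{ij},\ \varpi\,y\,t^6u^{-6}\se_{jk}\big]=\sy_{ik}.
\end{equation}

We now express \eqref{eq:relation} on $T$. Consider the sheaf of nonunital dg algebras $\cA=(\cO_T\otimes\sA_+,[\gamma,-])$ and its subcomplexes $\cA_n=\tau_{\le-n}\cA$. They satisfy $\cA_m\cA_n\subset\cA_{m+n}$. Tensor products with objects of $\Db(T)$ are derived. For $M\in\Db(T)$ and $\sy\in\rH^1(T,M\otimes\cA_7)$, the cup product and the graded commutator of $\cA_7$ give a class $[\sy,\sy]\in\rH^2(T,M\otimes M\otimes\cA_7)$.

\begin{lemma}\label{lem:quadratic}
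Let $N=\cO_C[-26]^{\oplus6}$. There are $M\in\Db(T)\cap\bD^{\le25}$, morphisms $\delta\colon M\to N[1]$ and $\mu\colon M\otimes M\to N$, and a class $\sy\in\rH^1(T,M\otimes\cA_7)$ such that:
\begin{enumerate}
\item $\bR\Gamma(T,\delta)$ is an isomorphism;
\item the image of $\delta(\sy)$ in $\rH^2(T,N\otimes\cA)=(\sA_+^{-24})^{\oplus6}$ is $(\sy_{ij})$;
\item $\delta(\sy)+\mu[\sy,\sy]=0$ in $\rH^2(T,N\otimes\cA_7)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The functor $G\mapsto(G\otimes\sA_+,\sum z_i\partial_i)$ is exact on $R$-modules, so it extends to their bounded derived category. Let $\cG$ be a bounded complex of coherent sheaves on $T$. It has a finite locally free resolution and $\cA$ is termwise free, so $\cG\otimes\cA$ can be computed termwise. Hence $\bR\Gamma(T,\cG\otimes\cA)$ is the value of our functor at $G=\bR\Gamma(T,\cG)$. For $\cG=\cO_C$ we have $G=\CC$ and we get the algebra $\sA_+$. The class $\zeta_i\in\Ext^1_R(\CC,\CC)$ of the module $\CC[z_i]/(z_i^2)$ acts on $\sA_+$ by the connecting homomorphism, which is $\pm\partial_i$.

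Let $F_\bullet\to\CC$ be the minimal graded free resolution over $R$. Let $B$ be the quotient of $F_\bullet\otimes_R\cO_T$ in which each summand $R(-j)$ of $F_\bullet$ contributes $\cO_{(13-j)C}$ if $j\le12$, and contributes $0$ otherwise. This is a quotient complex, because elements of $R_j$ vanish to order $j$ along $C$. It lies in degrees $[-12,0]$, so it has Tor-amplitude in $[-13,0]$. The complex $\bR\Gamma(T,B)$ is the quotient of $F_\bullet$ by its part of internal degree $>12$, and so is isomorphic to $\CC$. The augmentation of $F_\bullet$, and the homogeneous cocycles $F_{12}\to\CC$ representing $\zeta_i^{12}$, induce chain maps
\[
\beta_0\colon B\to\cO_C,\qquad\beta_i\colon B\to\cO_C[12]
\]
with $\bR\Gamma(\beta_0)=\mathrm{id}_\CC$ and $\bR\Gamma(\beta_i)=\zeta_i^{12}$.

Put $M=B[-25]^{\oplus6}$, and let $\delta$ be $\beta_0$ on each summand. Then (1) holds, and there is a unique $\sy\in\rH^1(T,M\otimes\cA)$ with $\delta(\sy)=(\sy_{ij})$. Define the $ik$-component of $\mu$ as the projection to the summand $(ij,jk)$ of $M\otimes M$, where $\{i,j,k\}=\{1,2,3\}$, followed by
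\[
B\otimes B[-50]\xrightarrow{\pm\beta_i\otimes\beta_{3+k}}\cO_C\otimes\cO_C[-26]\to\cO_C[-26].
\]
The $ik$-component of $\mu[\sy,\sy]$ is, up to sign, the left side of \eqref{eq:relation}. We choose the signs in $\mu$ so that (3) holds with coefficients in $\cA$.

Finally, $\cA/\cA_7\in\bD^{\ge-6}$, while $M$ and $N$ have Tor-amplitude in degrees $\ge12$. So replacing $\cA$ by $\cA_7$ changes neither $\rH^1(T,M\otimes\cA)$ nor $\rH^2(T,N\otimes\cA)$.
\end{proof}

\subsection*{From complexes to vector bundles}
Let $P=T\times\PP^{100}\times\PP^{100}$, with projection $p\colon P\to T$. Let $\omega'$ and $\omega''$ be the pullbacks of $\omega_{\PP^{100}}[100]$ from the last two factors. Put
\[
\cM'=p^*M\otimes\omega',\quad\cM''=p^*M\otimes\omega'',\quad\cM_1=\cM'\oplus\cM'',\quad\cM_2=p^*(N\oplus N)\otimes\omega'\otimes\omega''.
\]
Then $\bR p_*\cM'=\bR p_*\cM''=M$ and $\bR p_*\cM_2=N\oplus N$, and the cup product identifies $M\otimes M$ with $\bR p_*(\cM'\otimes\cM'')$. Since $\cM_2=p^!(N\oplus N)$, the maps $\delta\oplus\delta$ and $(\mu,\mu)$ are the direct images of morphisms
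\begin{equation}\label{eq:onP}
\cM_1\to\cM_2[1],\qquad\cM'\otimes\cM''\to\cM_2 .
\end{equation}

Call a quasi-coherent complex $\cG$ on $P$ \emph{negligible} if neither $\bR p_*\cG$ nor $\bR\Gamma(P,\cG)$ has cohomology in positive degrees. This property is stable under extensions, summands, filtered unions and the shift $[1]$.

The complex $\cM=\cM_1\oplus\cM_2$ lies in $\bD^{\le-75}$, and $\dim P=207<3\cdot75$. So for $n\ge3$ every twist of $\cM^{\otimes n}$ by a line bundle is negligible. Applying Serre vanishing for $n=0,1,2$, we fix a line bundle $\cO(1)$ on $P$, very ample over $\Spec R$, such that for $n,e\ge0$
\begin{equation}\label{eq:negligible}
\cM^{\otimes n}(e)\text{ is negligible if }n\ge3\text{ or }e\ge1 .
\end{equation}
A complex \emph{of level $e$} is a bounded complex in degrees $\le0$ whose terms are finite sums of line bundles $\cO(e')$ with $e'\ge e$.

\begin{lemma}\label{lem:bundle}
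For $\cG\in\Db(P)\cap\bD^{\le-1}$ and any $e$ there is a triangle $\cL\to\cF\to\cG$ with $\cF$ a vector bundle and $\cL$ of level $e$. The map $\cL^0\to\cF$ is surjective.
\end{lemma}

\begin{proof}
Choose a bounded above resolution $\cE^\bullet$ of $\cG^\vee[1]$ by finite sums of line bundles $\cO(-e')$ with $e'\ge e$. Since $\cG^\vee[1]$ has Tor-amplitude in degrees $\ge0$, the complex $\cE^\bullet$ is exact in negative degrees and the image $\cZ$ of $\cE^{-1}\to\cE^0$ is a subbundle. Now dualize the triangle $\cZ\to\cE^{\ge0}\to\cG^\vee[1]$.
\end{proof}

Apply the lemma with $e=1$ to $\cM'$ and $\cM''$. We get bundles $\cF'$ and $\cF''$ and a triangle $\cL_1\to\cF_1\to\cM_1$ with $\cF_1=\cF'\oplus\cF''$. Next choose $\cL_2\to\cF_2\to\cM_2$, with $\cL_2$ of positive level so large that
\[
\Ext^{>0}\big(\cF_1\oplus(\cF'\otimes\cF'')\oplus\cL_1^0,\ \cL_2\big)=0 .
\]
The morphisms \eqref{eq:onP} then lift to $\cF_1\to\cF_2[1]$ and $\cF'\otimes\cF''\to\cF_2$. The first lift is the connecting map of an extension
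\[
0\to\cF_2\to\cF\to\cF_1\to0 .
\]
The second defines a commutative product $a*b$ on $\cF$, by
\[
\Sym^2\cF\to\Sym^2\cF_1\to\cF'\otimes\cF''\to\cF_2\subset\cF .
\]
We have $\cF*\cF_2=0$, so all triple products vanish and the product is associative.

\begin{lemma}\label{lem:F}
The bundle $\cF(-1)$ is globally generated, and $\rH^{>0}(P,\cF)=0$. For $n,e\ge0$, the bundle $\cF^{\otimes n}(e)$ is negligible if $n\ge3$ or $e\ge1$.
\end{lemma}

\begin{proof}
The composition $\cL_1^0\to\cF_1\to\cF_2[1]$ becomes zero in $\cM_2[1]$, so it is zero by the choice of $\cL_2$. Hence $\cL_1^0\to\cF_1$ lifts to $\cF$, and $\cF$ is a quotient of $\cL_1^0\oplus\cL_2^0$.

For $i>0$ we have $\rH^i(\cF_j)=\rH^i(\cM_j)$. By Lemma \ref{lem:quadratic}(1), the only nonzero groups among these are $\rH^{25}(\cF_1)$ and $\rH^{26}(\cF_2)$, and the connecting map between them is bijective. So $\rH^{>0}(\cF)=0$.

Finally, $\cF^{\otimes n}(e)$ is an iterated extension of summands of $\cM^{\otimes n}(e)$ and of summands of complexes $\cM^{\otimes m}(e')[i]$ with $e'\ge1$ and $m,i\ge0$. The last claim follows from \eqref{eq:negligible}.
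\end{proof}

\subsection*{The singularity}
Consider the maps
\[
s_1\colon\Sym^2\cF\to\Sym\cF,\quad ab\mapsto ab-a*b,\qquad s_2=(z_1^2,\dots,z_{13}^2)\colon\cO_P^{\oplus13}\to\cO_P .
\]
Choose embeddings as subbundles $\phi_1\colon\Sym^2\cF\to\cP_1$ and $\phi_2\colon\cO_P^{\oplus13}\to\cP_2$, where the $\cP_j$ are sums of line bundles $\cO(e)$ with $e\ge1$. Define
\begin{align*}
W&=\{s_1=\phi_1\}\subset\Spec_P\Sym(\cF\oplus\cP_1),\\
\tX&=\{s_1=\phi_1,\ s_2=\phi_2\}\subset\Spec_P\Sym(\cF\oplus\cP_1\oplus\cP_2).
\end{align*}
Locally on $P$, these equations eliminate some of the coordinates in $\cP_1$ and $\cP_2$. So they form regular sequences, and $\tX\to W\to P$ are locally trivial bundles of affine spaces. In particular $\tX$ is smooth and irreducible. We regard sheaves on $W$ and $\tX$ as sheaves on $P$.

Setting $\cP_1=0$ gives a surjection of algebras $\cO_W\to\cO_P\oplus\cF$, where $\cF$ carries the product $*$. Let $\cJ$ be its kernel. Then $\cO_W=\cO_P\oplus\cF\oplus\cJ$ as an $\cO_P$-module, and $\cI=\cF\oplus\cJ$ is the ideal of the zero section $P\subset W$. Both $\cI$ and $\cJ$ are flat over $\cO_P$. The variety $\tX$ meets the zero section of its ambient bundle set-theoretically in
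\[
E=p^{-1}(C)=C\times\PP^{100}\times\PP^{100}.
\]

\begin{proposition}\label{prop:rational}
The sheaf $\cJ$ is negligible. The map $\pi\colon\tX\to X=\Spec\rH^0(\tX,\cO)$ is a resolution of rational singularities, which contracts $E$ to a point and is an isomorphism elsewhere.
\end{proposition}

\begin{proof}
Let $\Kos=\bigwedge^\bullet(\Sym^2\cF)\otimes\Sym\cF$ be the Koszul complex of $s_1$. It has an increasing filtration by the total degree in $\cF$. The first three graded pieces are $\cO_P$, $\cF$ and the acyclic complex $\Sym^2\cF\xrightarrow{\mathrm{id}}\Sym^2\cF$. The others lie in degrees $\le0$, and their terms are summands of $\cF^{\otimes n}$ with $n\ge3$. By Lemma \ref{lem:F}, the complex $\Kos/(\cO_P\oplus\cF)$ is negligible and $\rH^{>0}(P,\Kos)=0$.

The Koszul complex of $s_1-\phi_1$ resolves $\cO_W$, and it surjects onto $\Kos$ by setting $\cP_1=0$. The terms of the kernel are sums of summands of bundles $\cF^{\otimes n}(e)$ with $e\ge1$, so the kernel is negligible. Hence $\cJ\simeq\cO_W/(\cO_P\oplus\cF)$ is negligible. In the same way, the Koszul resolution of $\cO_\tX$ surjects with negligible kernel onto the tensor product of $\Kos$ with the Koszul complex of $s_2$. This tensor product is an iterated extension of complexes $\Kos[i]$ with $i\ge0$. Therefore $\rH^{>0}(\tX,\cO)=0$.

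By Lemma \ref{lem:F}, the bundle $\cF\oplus\cP_1\oplus\cP_2$ is a quotient of some $\cO(1)^{\oplus r}$. So $\tX$ is closed in the total space of $\cO(-1)^{\oplus r}$. This space has a projective morphism to an affine space over $R$, whose positive-dimensional fibers lie in the zero section. The Stein factorization of its restriction to $\tX$ is $\pi$. Thus $X$ is a normal affine variety, $\pi$ is projective, and its only positive-dimensional fiber is supported on the connected projective variety $E$. Zariski's main theorem completes the proof.
\end{proof}

\subsection*{Deforming the functor of global sections}
We use twisting cochains in the sense of Toledo and Tong \cite{TT78}. Fix a finite ordered affine open cover of $P$, and let $\Cech(-)$ be the total \v Cech complex. It is exact on quasi-coherent sheaves and has an associative cup product. In particular $\fA=\Cech(\cI\otimes p^*\cA_7)$ is a nonunital dg algebra. The product vanishes on its quotient $\Cech(\cF_1\otimes p^*\cA_7)$.

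\begin{lemma}\label{lem:MC}
There is $\theta\in\fA^1$ with $d\theta+\theta^2=0$, whose class in $\rH^1(P,\cF_1\otimes p^*\cA_7)$ maps to
\[
(\sy,\sy)\in\rH^1(P,\cM_1\otimes p^*\cA_7)=\rH^1(T,M\otimes\cA_7)^{\oplus2}.
\]
\end{lemma}

\begin{proof}
Since $\dim T=7$, the projection formula gives
\begin{equation}\label{eq:vanishing}
\rH^{>0}(P,\cG\otimes^\bL p^*\cB)=0\qquad\text{for $\cG$ negligible and }\cB\in\bD_{\mathrm{qc}}^{\le-7}(T).
\end{equation}
Taking $\cG=\cL_j$, we get $\rH^i(\cF_j\otimes p^*\cA_7)=\rH^i(\cM_j\otimes p^*\cA_7)$ for $i>0$. Choose cocycles $\theta'$ and $\theta''$, with coefficients in $\cF'$ and $\cF''$, which represent $\sy$. Lift $\theta'+\theta''$ to a cochain $\bar\theta$ with coefficients in the algebra $\cI/\cJ=(\cF,*)$. Then
\[
d\bar\theta+\bar\theta^2=d\bar\theta+\theta'*\theta''+\theta''*\theta'
\]
is a cocycle with coefficients in $\cF_2$. We compute its class in $\rH^2(T,N\otimes\cA_7)^{\oplus2}$. The first term gives $(\delta(\sy),\delta(\sy))$. The other two give $(\mu[\sy,\sy],\mu[\sy,\sy])$, by graded commutativity of the cup product on cohomology. The sum is zero by Lemma \ref{lem:quadratic}(3). Since $\cF*\cF_2=0$, we can correct $\bar\theta$ by a cochain with coefficients in $\cF_2$ so that $d\bar\theta+\bar\theta^2=0$.

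For $n\ge7$ put $\fJ_n=\Cech(\cJ\otimes p^*\cA_n)\subset\fA$. Then $\fA\fJ_n+\fJ_n\fA\subset\fJ_{n+1}$. Moreover $\rH^2(\fJ_n/\fJ_{n+1})=0$, by \eqref{eq:vanishing} and Proposition \ref{prop:rational}. Let $\theta\in\fA^1$ be a lift of $\bar\theta$, so that $\rho=d\theta+\theta^2\in\fJ_7$. If $\rho\in\fJ_n$, then the identity $d\rho=\rho\theta-\theta\rho$ shows that $\rho$ is a cocycle modulo $\fJ_{n+1}$. So we can change $\theta$ by an element of $\fJ_n$ to achieve $\rho\in\fJ_{n+1}$. For large $n$ the complex $\fJ_n$ is zero in degree $2$, and then $\rho=0$.
\end{proof}

The element $\Theta=\gamma+\theta$ of $\Cech(\cO_\tX)\otimes\sA$ satisfies $\check d\Theta+\Theta^2=0$, where $\check d$ is the \v Cech differential. So for a bounded complex $\cG$ of coherent sheaves on $\tX$ we can form the right dg $\Lambda[u^{\pm1}]$-module
\[
\Phi(\cG)=\big(\Cech(\cG)\otimes\sV,\ d+\Theta\big).
\]
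This dg functor is exact on sheaves, so it descends to $\Db(\tX)$. Let $\Db_E(\tX)$ be the subcategory of complexes acyclic outside $E$. It contains $\cK_\pi$, and we put $\cQ_E=\Db_E(\tX)/\cK_\pi$.

\begin{proposition}\label{prop:functor}
The functor $\Phi(-)\otimes_\Lambda^\bL\DD$ induces a functor $\Psi\colon\cQ_E\to\Perf\DD[u^{\pm1}]$. The composition
\[
\rK_n(\Db_E(\tX))\to\rK_n(\cQ_E)\xrightarrow{\Psi}\rK_n(\Perf\DD[u^{\pm1}])
\]
is zero for every $n$.
\end{proposition}

\begin{proof}
The functions $z_i$ and the ideal $\cI$ vanish on $E$. Hence
\begin{equation}\label{eq:onE}
\Phi(\cG)=\bR\Gamma(E,\cG)\otimes\sV\qquad\text{for }\cG\in\Db(E).
\end{equation}
These objects generate $\Db_E(\tX)$ under shifts and cones. So for every $\cG\in\Db_E(\tX)$, the module $\Phi(\cG)$ is obtained from $\Lambda[u^{\pm1}]$ by finitely many shifts and cones. Since $\theta$ has coefficients in $\fm$, there is a natural map
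\[
\Phi(\cG)\otimes^\bL_\Lambda\Lambda/\fm\to\big(\Cech(\cG)\otimes\sV/\sV\fm,\ d+\gamma\big).
\]
It is a quasi-isomorphism, as one checks on $\Db(E)$. Its target is obtained by applying the exact functor $G\mapsto(G\otimes\sV/\sV\fm,\gamma)$ to the bounded complex of $R$-modules $\Cech(\cG)$. If $\cG\in\cK_\pi$, then $\Cech(\cG)$ is acyclic, so the target is acyclic. Lemma \ref{lem:nakayama} then gives $\Phi(\cG)\otimes^\bL_\Lambda\DD=0$. This defines $\Psi$.

By d\'evissage $\rK_n(\Db_E(\tX))=\rG_n(E)$. The last claim follows from \eqref{eq:onE}, because the graded vector space $U$ has Euler characteristic zero.
\end{proof}

\begin{lemma}\label{lem:morphisms}
There are morphisms $\xi\colon\cO_E\to\cO_E[1]$ and $\eta_{ij}\colon\cO_E\to\cO_E[-24]$ in $\cQ_E$ which act on $\Psi(\cO_E)=\sV\otimes_\Lambda\DD$ as $\pm\gamma_1$ and $\pm\sy_{ij}$, respectively.
\end{lemma}

\begin{proof}
View $E$ as a divisor in $P$. The quotient algebra $\cO_{2E}\oplus\cF'|_E$ of $\cO_P\oplus\cF$ defines a closed subscheme $E'\subset W$. The functions $z_i^2$ vanish on $E'$, so setting $\cP_2=0$ embeds $E'$ in $\tX$. We get an exact sequence on $\tX$,
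\[
0\to\cN\to\cO_{E'}\to\cO_E\to0,\qquad\cN=\cO_E(-E)\oplus\cF'|_E,
\]
in which $\cN$ is an ideal of square zero. The restriction of $\Theta$ to $E'$ is therefore a cocycle, with a class
\[
[\Theta]\in\bigoplus_j\rH^j(E,\cN)\otimes\sA^{1-j}.
\]
After applying $\Phi$, the connecting map $\sV\to\rH^*(E,\cN)\otimes\sV$ is multiplication by $[\Theta]$.

Since $\bR\Gamma(E,\cO_E)=\CC$, the evaluation map $\bR\Gamma(E,\cN)\otimes\cO_E\to\cN$ is invertible in $\cQ_E$. So a linear form $\ell$ on $\rH^j(E,\cN)$ defines a morphism
\[
\cO_E\to\cN[1]\xleftarrow{\ \sim\ }\bR\Gamma(E,\cN)\otimes\cO_E[1]\xrightarrow{\ \ell\ }\cO_E[1-j]
\]
in $\cQ_E$. By \eqref{eq:onE} it acts as $\pm(\ell\otimes\mathrm{id})[\Theta]$.

The component of $[\Theta]$ in $\rH^0(\cO_E(-E))\otimes\sA^1=R_1\otimes\sA^1$ is $\sum z_i\gamma_i$. Taking for $\ell$ the coefficient of $z_1$ gives $\xi$. The morphism $\cF'\to\cM'\xrightarrow{\delta}\cO_E[-25]^{\oplus6}\otimes\omega'$ factors through $\cF'|_E$ by adjunction, so it defines six linear forms on $\rH^{25}(E,\cN)$. By Lemmas \ref{lem:MC} and \ref{lem:quadratic}(2), their values on $[\Theta]$ are the $\pm\sy_{ij}$. They give the $\eta_{ij}$.
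\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:counter}]
Take $\pi$ from Proposition \ref{prop:rational}, and consider the degree zero endomorphism
\[
w=\xi^{48}\eta_{12}\eta_{21}
\]
of $\cO_E$ in $\cQ_E$. The object $\bR\pi_*\cO_E$ is a skyscraper sheaf, so it has no endomorphisms of negative degree, and $\bR\pi_*(w)=0$. The functor $\cQ_E\to\Db(X)$ kills no nonzero object, so it reflects isomorphisms. Hence $1-w$ is an automorphism of $\cO_E$ in $\cQ_E$, and its class $[1-w]\in\rK_1(\cQ_E)$ maps to zero in $\rG_1(X)$. All our functors are $\CC$-linear, so $a\mapsto[1-w]\cdot a$ defines a homomorphism
\[
\rK_{n-1}(\CC)\to\Ker\big(\rK_n(\cQ_\pi)\to\rG_n(X)\big).
\]

Let $a$ lie in its kernel. The boundary map $\rK_n(\cQ_E)\to\rK_{n-1}(\cK_\pi)$ factors through $\rK_n(\cQ_\pi)$, so it kills $[1-w]\cdot a$. Thus this class comes from $\rK_n(\Db_E(\tX))$, and Proposition \ref{prop:functor} gives $[\Psi(1-w)]\cdot a=0$. On the other hand, Lemma \ref{lem:morphisms} gives
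\[
\Psi(w)=\pm\lambda_1^{24}\,\sy_{12}\sy_{21}=\pm\varpi\,t^{-24}y^2\,\se_{11}.
\]
So $\Psi(1-w)$ is a diagonal automorphism of a free module, with one entry equal to $c=1\mp t^{-24}y^2$ and the others equal to $1$. By Lemma \ref{lem:symbol}, the element $a$ is torsion.

Finally, $\rK_{n-1}(\CC)_\QQ\ne0$ for every $n\ge1$, because a symbol in $n-1$ algebraically independent numbers has nonzero image under $d\log$ in $\Omega^{n-1}_{\CC/\QQ}$.
\end{proof}

\end{document}
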